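\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{setup}[subsubsection]{Setup}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Kb}{\overline K}
\newcommand{\QZ}{\Q_p/\Z_p}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
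\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\tr}{tr}

\title[Tate classes and rational homotopy types]{Tate classes with unipotent coefficients and reconstruction from rational homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider smooth subvarieties of abelian varieties with ample cotangent bundle, of any dimension, over a finitely generated field of characteristic zero. We show that their geometric isomorphism classes are distinguished by the Galois action on the $\Q_p$-homotopy type, for any one prime $p$. A homotopy equivalence has a graph, which is a Tate class with coefficients in a pro-unipotent sheaf. We prove that such a class has bounded denominators, so that it extends to a tower of abelian covers. We then use perfectoid residue fields to prove that it is algebraic.
\end{abstract}

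\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $K$ be a finitely generated field of characteristic zero, with absolute Galois group $G$. Grothendieck's anabelian programme asks which $K$-varieties can be recovered from their \'etale fundamental groups. For hyperbolic curves, Mochizuki showed that the geometrically pro-$p$ quotient is enough \cite{Moc99}. Schmidt and Stix posed the question for the whole \'etale homotopy type, and answered it for smooth subvarieties of products of hyperbolic curves \cite{SS16}. More recent work treats iterated fibrations in curves \cite{Car26} and metabelian quotients for curves \cite{Met26}.

These results start from profinite objects, and so have finite \'etale covers at their disposal. The invariant which belongs to the theory of motives is a much coarser one. It is the commutative differential graded algebra
\[ \cA(X)=\mathbf R\Gamma(X_{\Kb},\Q_p), \]
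called the $\Q_p$-homotopy type \cite[\S5]{Del80}. It determines the unipotent fundamental group of \cite{Del89}, but it comes with neither a lattice nor any finite covers. The problem we consider is whether $\cA(X)$, with its Galois action, can still determine a variety of higher dimension. On the Hodge side, the Torelli theorems of Hain and Pulte \cite{Hai87,Pul88} concern curves and use the integral structure. A Hodge-theoretic form of the question for homotopy types is discussed in \cite{Wan26}.

We work with smooth, projective, geometrically connected varieties of positive dimension which satisfy
\begin{equation*}\tag{$*$}
\text{the Albanese map is a closed immersion, and the cotangent bundle is ample.}
\end{equation*}
By a theorem of Debarre \cite{Deb05}, this holds for a general, sufficiently ample complete intersection of dimension $d$ in an abelian variety of dimension at least $2d$. When $d\geq2$, such a variety has the same fundamental group as the abelian variety, and has no non-constant map to a hyperbolic curve.

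A \emph{Galois-invariant equivalence} $\cA(Y)\to\cA(X)$ will mean an isomorphism in the homotopy category of commutative differential graded algebras which commutes with each element of $G$. We ask for no coherence or continuity of the homotopies.

\begin{theoremu}[\ref{theo: main}]
Let $X$ and $Y$ satisfy $(*)$, and let $\alpha\colon\cA(Y)\to\cA(X)$ be a Galois-invariant equivalence. Then there is an isomorphism $f\colon X_{\Kb}\to Y_{\Kb}$ such that $f^*=\alpha$ on $\rH^1$. If $Y_{\Kb}$ is preserved by no non-zero translation of its Albanese variety, then $f$ is unique, is defined over $K$, and satisfies $f^*=\alpha$ on all of $\rH^*$.
\end{theoremu}

Curves of genus at least two satisfy $(*)$, but our concern is with dimension $d\geq2$. There the fundamental group does not suffice, and the graph of $\alpha$ is a Tate class of codimension $d$ on $X\times Y$, for which the Tate conjecture is not known.

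The extra information in $\alpha$ is that its graph lifts to homology with coefficients in a pro-unipotent sheaf. This homology group is the completion $\widehat N$, at the trivial character, of the Iwasawa module $N$ attached to a tower of abelian covers of $X\times Y$. Elements of $\widehat N$ are formal power series with arbitrary denominators. Our first result shows that Galois invariance bounds them.

\begin{theoremu}[\ref{theo: bounded}]
Let $S$ be smooth and projective over $K$, with a tower of covers whose group is a lattice $T$ in the rational Tate module of an abelian variety. Assume that the homology jump locus in degree $2d+i$ has codimension at least $i+2$, for all $i\geq1$. Then, after enlarging $T$, every Galois-invariant element of $\widehat N$ lies in $N[1/p]$.
\end{theoremu}

Convergence on a \emph{small} polydisc follows from the existence of Galois elements acting as homotheties, as in the work of Litt \cite{Lit18}. We need boundedness on the entire character space. In one variable we obtain it by Newton interpolation, in a form related to the $q$-Mahler expansions of \cite{Con00}. We reduce to one variable using the one-dimensional $p$-divisible groups supplied by Scholze and Weinstein \cite{SW13}.

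The second result is a case of the Tate conjecture for norm-compatible classes. We state it here for the tower attached to a morphism. The version in the text allows $p$-adic linear combinations of morphisms, which we need because $\alpha$ is not known in advance to be rational on $\rH^1$.

\begin{theoremu}[\ref{theo: tate}]
Let $S$ be a proper variety of dimension $2d$ over a finite extension of $\Q_p$, and $h\colon S\to B$ a semismall morphism to an abelian variety. Let $S_m$ be the pullback of $[p^m]\colon B\to B$. If $\eta_m\in\rH_{2d}(S_m,\Z_p)(-d)$ are Galois-invariant and compatible under pushforward, then $\eta_0$ is a $\Z_p$-linear combination of classes of subvarieties contracted by $h$.
\end{theoremu}

We start from the method by which Scholze \cite{Sch15} and He \cite{He24} prove vanishing theorems for completed cohomology, and use it to control Galois-equivariant functionals on the top non-zero group. An excision argument then confines the support of $(\eta_m)$. The idea of playing $p$-divisibility in a tower against differential forms is due to Mochizuki \cite{Moc99}.

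Ampleness of the cotangent bundle is used to verify the hypotheses of both results. We do not treat other subvarieties of general type, such as hypersurfaces of dimension at least two. Nor do we claim that $\alpha$ is homotopic to $f^*$.

The article is organised as follows. In \S\ref{sec: prelim} we collect facts about towers, weights and varieties satisfying $(*)$. The boundedness theorem is proved in \S\ref{sec: bounded} and the algebraicity theorem in \S\ref{sec: tate}; these two sections are independent. In \S\ref{sec: main} we apply both to the graph of $\alpha$.

\subsection*{Notation and conventions}
\begin{itemize}
\item The prime $p$ is fixed and arbitrary. The field $K$ is finitely generated over $\Q$, except in \S\ref{sec: tate}, where it is finite over $\Q_p$. In both cases $G=\mathrm{Gal}(\Kb/K)$.
\item Cohomology of a $K$-variety means \'etale cohomology over $\Kb$. For $S$ proper, $\rH_i(S,\Z_p)$ is the Pontryagin dual of $\rH^i(S,\QZ)$.
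\item For a tower $(U_m)$ of finite \'etale covers we put $\rH^i_c(U_\infty,-)=\varinjlim_m\rH^i_c(U_m,-)$.
\item Projective bundles parametrise lines.
\end{itemize}

\section{Preliminaries}\label{sec: prelim}

\subsection{Towers and Iwasawa modules}\label{sec: towers}

Let $B$ be an abelian variety over $K$, let $V=V_pB$, and let $T=p^{-t}T_pB$ for some $t$. Put
\[ \Lambda=\Z_p[[T]],\qquad R=\Lambda[1/p]. \]
For a character $\chi$ of $T$ of finite order, let $\fm_\chi$ be the kernel of $R\to\Q_p(\chi)$. We write $\fm$ when $\chi=1$. The $\fm$-adic completion of $R$ is $\widehat R=\prod_j\Sym^jV$, and we write $[v]=\exp(v)\in\widehat R$ for $v\in V$. For $v\in T$ this is the usual group element.

Let $S$ be proper and geometrically connected over $K$. A \emph{$T$-tower} on $S$ is a compatible system of torsors $S_m\to S$ under the \'etale $K$-groups $T/p^m$. Fix $d$, and set
\[ N=\varprojlim_m\rH_{2d}(S_m,\Z_p)(-d)=\Hom\bigl(\rH^{2d}(S_\infty,\QZ),\QZ(-d)\bigr). \]
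This is a $\Lambda$-module with a semilinear $G$-action. An embedding $\Kb\subset\C$ and a triangulation of $S(\C)$ give a bounded complex $C_\bullet$ of finite free $\Lambda$-modules. We write $\rH_i(S,M)=\rH_i(C_\bullet\otimes_\Lambda M)$, so that $N=\rH_{2d}(S,\Lambda)(-d)$ is finitely generated.

Let $\cP_j$ be the unipotent sheaf of polynomial functions of degree at most $j$ on the fibres of the tower, and $\cP=\varinjlim\cP_j$. The dual of $\cP_j$ is the local system $R/\fm^{j+1}$. Hence
\[ \widehat N:=N\otimes_\Lambda\widehat R=\Hom\bigl(\rH^{2d}(S,\cP),\Q_p(-d)\bigr). \]

We modify towers in two ways. \emph{Enlarging} $T$ to $T'$ replaces $N$ by $N\otimes_\Lambda\Z_p[[T']]$ and does not change $\widehat N$. \emph{Twisting} by a continuous cocycle $b\colon G\to T$ changes only the $K$-structure of the $S_m$, and multiplies the action of $g$ on $N$ by $[b_g]$.

\subsection{Weights}

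We use the following consequence of results of Bogomolov, Deligne and Serre.

\begin{lemma}\label{lemma: weight}
Let $W$ be smooth and projective over $K$. For every $a\in\Z_p^\times$ close enough to $1$, some element of $G$ acts as $a$ on $V$ and trivially on $\rH_{2d}(W,\Q_p)(-d)$.
\end{lemma}

\begin{proof}
Specialisation only makes the image of $G$ smaller, so we may assume that $K$ is a number field. The sum of the two representations is Hodge--Tate. The image of $G$ is therefore open in the $\Q_p$-points of its Zariski closure \cite{Bog80,Ser81}. That closure contains the semisimple part of a Frobenius element at a good place. By \cite{Del80} its eigenvalues have weight $-1$ on the first summand and weight $0$ on the second. Any multiplicative relation among them thus has total degree zero in the eigenvalues on $V$. It follows that the algebraic group generated by this element contains $(a,1)$ for every scalar $a$.
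\end{proof}

\subsection{Varieties with ample cotangent bundle}\label{sec: ample}

Let $Y$ satisfy $(*)$ over an algebraically closed field of characteristic zero, with dimension $d$ and Albanese variety $B$. Translating tangent vectors to the origin gives a \emph{finite} morphism $\PP(TY)\to\PP(\Lie B)$ \cite[Proposition 1]{Deb05}. The Euler characteristic $(-1)^dc_d(\Omega_Y)$ is non-zero \cite{BG71}. In particular, the group of translations preserving $Y$ is finite.

Over $\C$, write $\Char(B)=\Hom(\rH_1(B,\Z),\C^\times)$.

\begin{lemma}\label{lemma: jump}
The set $\{\chi\in\Char(B):\rH^{d+i}(Y,\C_\chi)\neq0\}$ has codimension at least $4|i|$.
\end{lemma}

\begin{proof}
By \cite{Sim93}, each component has the form $\chi_0\cdot\Char(B/B')$ for an abelian subvariety $B'$. Its codimension is $2\dim B'$. Let $e$ be the largest dimension of a fibre of $\pi\colon Y\to B/B'$. The projectivised tangent bundle of the smooth part of a reduced fibre maps to $\PP(\Lie B')$ with finite fibres. Hence $2e\leq\dim B'$.

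The complex $\mathbf R\pi_*\C_{\chi_0}[d]$ lies in perverse degrees $[-e,e]$. A perverse sheaf on an abelian variety, twisted by a general character, has cohomology only in degree zero \cite{KW15}. Therefore $|i|\leq e$, and $4|i|\leq2\dim B'$.
\end{proof}

\subsection{Rational homotopy types}\label{sec: rht}

We identify commutative differential graded $\Q_p$-algebras with $E_\infty$-algebras. By the K\"unneth formula, $\cA(X\times Y)$ is the coproduct of $\cA(X)$ and $\cA(Y)$ in the homotopy category.

The thick subcategory generated by $\Q_p$ in the derived category of $X_{\Kb}$ is tensor equivalent to the category of perfect $\cA(X)$-modules \cite[\S7.1.2]{Lur17}. A morphism $\gamma\colon\cA(S)\to\cA(X)$ therefore gives a tensor functor $\gamma^*$ between these subcategories. It preserves iterated extensions of $\Q_p$, that is, unipotent sheaves, and it induces maps $\rH^i(S,\mathcal E)\to\rH^i(X,\gamma^*\mathcal E)$. Homotopic morphisms give tensor isomorphic functors.

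\section{Boundedness of invariant classes}\label{sec: bounded}

Choose a basis of $T$, so that $\Lambda=\Z_p[[q_1-1,\dots,q_r-1]]$ is the coordinate ring of $\widehat{\mathbb G}_m^r$ and $\widehat R=\Q_p[[q_1-1,\dots,q_r-1]]$.

\subsection{Reduction to one variable}

A \emph{one-parameter subgroup} will mean a homomorphism $\iota\colon\cG\to\widehat{\mathbb G}_m^r$ over $\cO_L$. Here $L$ is any complete algebraically closed extension of $\C_p$, and $\cG$ is a one-dimensional formal group of finite height, with coordinate $Z$.

\begin{proposition}\label{prop: curve}
Let $F\in\widehat R$. If $F\circ\iota\in\cO_L[[Z]]$ for every one-parameter subgroup, then $F\in\Lambda$.
\end{proposition}

\begin{proof}
\emph{Step 1: a bounded function on each irrational leaf.}
Let $v\in L^r$ have entries linearly independent over $\Q_p$, and put
\[ H_v=\{z:|z_i-1|<1,\ \log z\in Lv\}. \]
By \cite[Theorem B]{SW13}, taking the Tate module and the Lie algebra identifies $p$-divisible groups over $\cO_L$ with pairs $(M,W)$, where $M$ is a finite free $\Z_p$-module and $W\subset M\otimes L(-1)$ is a subspace. The map of pairs $(\Z_p(1)^r,Lv)\to(\Z_p(1)^r,L^r)$ thus gives a homomorphism $\iota\colon\cG\to\mu_{p^\infty}^r$ with $\dim\cG=1$. No non-zero $\Q_p$-linear form kills $v$, so $\cG$ has no \'etale quotient and is a formal group of height $r$.

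The generic fibre of $\cG$ and the space $H_v$ are both \'etale over the line $Lv$ via the logarithm. On points over any complete algebraically closed extension of $L$, both logarithms are surjective with kernel the torsion subgroup, and $\iota$ is bijective on torsion. Hence $\iota$ identifies the open unit disc with $H_v$. By hypothesis, there is an analytic function $F_v$ on $H_v$, bounded by $1$, whose Taylor expansion at the identity is the restriction of $F$. This characterises $F_v$, so its formation commutes with extension of $L$.

\emph{Step 2: analytic dependence on the leaf.}
Take $w\in\cO_{\C_p}^r$ with entries linearly independent over $\Q_p$. On the Berkovich open unit disc $\mathbb D$ over $\C_p$, with coordinate $u$, set
\[ z(u)=(1+uw_i)_i,\qquad v(u)=u^{-1}\log z(u). \]
Thus $v(0)=w$. Let $\Sigma$ be the union of the zero sets of the functions $\mu\cdot v(u)$, for primitive $\mu\in\Z_p^r$. None of these functions vanishes at $0$, and the set of such $\mu$ is compact. By Weierstrass preparation, $\Sigma$ meets each closed subdisc in a compact subset of $\C_p\setminus\{0\}$.

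At a geometric point $x$ of $\mathbb D\setminus\Sigma$, define $\varphi(x)=F_{v(x)}(z(x))$. We claim that $\varphi$ is an analytic function. This can be checked \'etale locally.

Suppose that $x\neq0$, and let $L$ be the completed algebraic closure of its residue field. With $\iota$ attached to $v(x)$, write $z(x)=\iota(Z_0)$. Choose $\rho>1$ in $|\C_p^\times|$ with $\rho|Z_0|<1$. Values of analytic functions on \'etale neighbourhoods of $x$ are dense in $L$. So we can approximate $\iota(Z_0\tau)$, uniformly on $|\tau|\leq\rho$, by a vector of polynomials $P(\tau)$ whose coefficients are functions on such a neighbourhood. After a small change in the constant and linear terms, we have $P(0)=1$ and $P(1)=z(u)$ identically. Put
\[ \epsilon(\tau)=\log P(\tau)-\frac{\log P_1(\tau)}{v_1(u)}\,v(u). \]
Then $\epsilon(0)=\epsilon(1)=0$. For a good enough approximation, the inequalities $|P_i-1|<1$ and $|\epsilon_i|<|p|^2$ hold on the disc $|\tau|\leq\rho$ over $x$. By compactness they hold over a neighbourhood of $x$.

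Over each point $y$ of this neighbourhood, $\psi=P\exp(-\epsilon)$ maps the disc into $H_{v(y)}$, with $\psi(0)=1$ and $\psi(1)=z(y)$. The formal series $F(\psi(\tau))=\sum c_j\tau^j$ has analytic coefficients, and at $y$ it is the Taylor series of $F_{v(y)}\circ\psi$. Hence $|c_j(y)|\leq\rho^{-j}$ and $\varphi(y)=\sum c_j(y)$. The convergence is uniform, which proves the claim near $x$.

Near $x=0$, apply the same argument to $\psi(\tau)=\exp(\tau v(u))$ on a small disc, and evaluate at $\tau=u$. This proves the claim, and shows that the Taylor series of $\varphi$ at $0$ is
\[ F(z(u))=\sum_jF_j(w)u^j, \]
where $F_j$ is the part of $F$ which is homogeneous of degree $j$ in the $q_i-1$.

\emph{Step 3: removing the singularities.}
Fix $\rho<1$ in $|\C_p^\times|$, and choose $0<\delta<\rho$ with $|u|\geq\delta$ on $\Sigma$. For small $\varepsilon\in|\C_p^\times|$, cover $\Sigma\cap\{|u|\leq\rho\}$ by finitely many disjoint open discs of radius $\varepsilon$ centred in $\Sigma$. On their complement in $\{|u|\leq\rho\}$ we have the Mittag-Leffler decomposition $\varphi=\varphi_0+\sum\varphi_i$. Here $\varphi_0$ is analytic on $|u|\leq\rho$, and $\varphi_i$ is analytic outside the $i$-th disc and zero at infinity. All terms are bounded by $1$.

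On $|u|<\delta$ we therefore have $|\varphi_i|\leq\varepsilon/\delta$. As $\varepsilon\to0$, the Taylor coefficients of $\varphi_0$ tend to those of $\varphi$, so $|F_j(w)|\rho^j\leq1$. Letting $\rho\to1$ gives $|F_j(w)|\leq1$.

Finally, given $j$, choose $w$ whose reduction has $\mathbb F_p$-linearly independent entries and is general enough that $|F_j(w)|$ is the Gauss norm of $F_j$. We conclude that $F_j$ has integral coefficients.
\end{proof}

\subsection{Interpolation}

Let $\Gamma=1+p^k\Z_p$, with $k\geq2$.

\begin{definition}
A function $f\colon\Gamma\to\Lambda$ satisfies the \emph{moment condition} if the following holds for all $n,j\geq0$ and every character $\chi$ of order $p^n$. On each congruence class modulo $p^n$, the function $a\mapsto f(a)\bmod\fm_\chi^{j+1}$ is a polynomial in $a$ of degree at most $j$.
\end{definition}

Taking $\chi=1$, we see that each coefficient of $f(a)\in\widehat R$ is a polynomial in $a$. We may therefore evaluate at $a=0$ to get an element $f(0)\in\widehat R$.

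\begin{proposition}\label{prop: interp}
If $f$ satisfies the moment condition, then $f(0)\in\Lambda$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop: curve}, it is enough to show that $f(0)\circ\iota$ is integral for each one-parameter subgroup. Choose distinct elements $a_0,a_1,\ldots$ of $\Gamma$. Put $f_i=f(a_i)\circ\iota$ and $x_i=[a_i]_{\cG}(Z)$, both in $\cO_L[[Z]]$, and form the divided differences
\[ \delta_n=\sum_{i=0}^n\frac{f_i}{\prod_{l\leq n,\;l\neq i}(x_i-x_l)}. \]
We claim that $\delta_n\in\cO_L[[Z]]$. Up to a unit, $x_i-x_l$ equals $[a_i-a_l]_{\cG}(Z)$. Since the height is finite, this is a unit times a distinguished polynomial whose roots are torsion points. By Weierstrass division, we only need to show that $\delta_n$ has no pole at a torsion point $z$.

Let $z$ have order $p^e$, and use $s=\log_{\cG}Z$ as a local coordinate at $z$. Group the indices $i$ according to the class of $a_i$ modulo $p^e$, or equivalently according to the point $z'=[a_i]z$. Fix one group.

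The character $\iota(z)$ has order dividing $p^e$. By the moment condition, the coefficient of $s^j$ in $f_i$ is, within this group, a polynomial in $a_i$ of degree at most $j$. Thus $f_i$ is one fixed power series evaluated at $(s,a_is)$. Since $a_is=\log_{\cG}x_i$ and $\log_{\cG}z'=0$, we can write $f_i=\Psi(s,x_i-z')$, with $\Psi\in L[[s,y]]$ independent of $i$.

The contribution of the group to $\delta_n$ is then the divided difference in $y$, at the nodes $x_i-z'\in sL[[s]]$, of
\[ \Psi(s,y)\prod_l(z'+y-x_l)^{-1}, \]
where $l$ runs over the indices outside the group. This expression lies in $L[[s,y]]$, so its divided differences lie in $L[[s]]$. The claim follows.

As $Z$ divides each $x_i$, the Newton series
\[ \Phi(Z,x)=\sum_n\delta_n\prod_{i<n}(x-x_i) \]
converges in $\cO_L[[Z,x]]$, and $\Phi(Z,x_i)=f_i$ for all $i$. The coefficients of $\Phi(Z,[a]_{\cG}Z)$ and of $f(a)\circ\iota$ are polynomials in $a$ which agree at every $a_i$. They therefore agree at $a=0$, and $f(0)\circ\iota=\Phi(Z,0)$ is integral.
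\end{proof}

\subsection{The boundedness theorem}

\begin{theorem}\label{theo: bounded}
Let $S$ be smooth, projective and geometrically connected over $K$, with a $T$-tower. Suppose that, for all $i\geq1$, every prime $\mathfrak p\subset R$ with $\rH_{2d+i}(S,\kappa(\mathfrak p))\neq0$ has height at least $i+2$. Then:
\begin{enumerate}
\item the $R$-module $Q=\mathrm{coker}(C_{2d+1}\to C_{2d})[1/p]$ is reflexive, and in particular $N[1/p]$ and $\widehat N$ are torsion free;
\item after enlarging $T$, every $G$-invariant element of $\widehat N$ lies in $N[1/p]$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Localise at a prime of height $h$. Up to split acyclic summands, $C_\bullet$ then vanishes in degrees above $2d+\max(h-2,0)$. By induction on $h$, its homology in degrees above $2d$ has finite length, and so vanishes by the acyclicity lemma. Thus the localisation of $Q$ has projective dimension at most $\max(h-2,0)$, and depth at least $\min(h,2)$. Since $R$ is regular, $Q$ is reflexive.

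(2) Let $G'$ be the kernel of the action of $G$ on $V$. By Lemma \ref{lemma: weight}, the image of $G$ contains a group of scalars $\Gamma=1+p^k\Z_p$. Let $G''$ be its preimage, so that $G''/G'=\Gamma$. We write $\sigma_a$ for the action of $a\in\Gamma$ on the $G'$-invariants of a $G''$-module.

\emph{Step 1: a uniform bound at torsion characters.}
Let $\chi$ have order $p^n$. The ideal $\fm_\chi$ is stable under $G''$, so $G''$ acts on
\[ M_j=\rH_{2d}(S,R/\fm_\chi^{j+1})(-d). \]
The space $M_0$ is a semilinear representation over $\Q_p(\chi)$, of dimension at most the rank of $C_{2d}$. It is a direct summand of $\rH_{2d}(S_n,\Q_p)(-d)$. Let $M_0^{\rm ss}$ be its semisimplification, and $W=(M_0^{\rm ss})^{G'}$. By Lemma \ref{lemma: weight}, the group $\Gamma$ acts on $W$ through a finite quotient.

If $a\equiv1\bmod p^{\max(n,k)}$, then $\sigma_a$ is $\Q_p(\chi)$-linear on $W$. It commutes with the semilinear action of $\Gamma$, so its characteristic polynomial has coefficients in $\Q_p(\chi)^\Gamma\subset\Q_p(\mu_{p^k})$. Its eigenvalues are thus $p$-power roots of unity whose degree over $\Q_p$ is bounded independently of $\chi$. Hence there is an integer $c$, independent of $\chi$, such that
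\[ \Gamma_n=1+p^{\max(n,k)+c}\Z_p \]
acts trivially on $W$.

\emph{Step 2: the action on jets.}
We claim that $M_j^{G'}$ is a direct sum of subspaces on which $\Gamma_n$ acts by the characters $a^i$, for $0\leq i\leq j$.

The map $t\mapsto p^{-n}([p^nt]-1)$ gives equivariant isomorphisms $\fm_\chi^i/\fm_\chi^{i+1}\cong\Q_p(\chi)\otimes\Sym^iV$. So $M_j$ has a filtration whose $i$-th graded piece is a subquotient of $M_0\otimes\Sym^iV$. The normal subgroup $G'$ acts semisimply on $M_0^{\rm ss}$. Refining the filtration, we see that $M_j^{G'}$ is an iterated extension of subquotients of the $W\otimes\Sym^iV$, on which $\Gamma_n$ acts by $a^i$.

It remains to see that each $\sigma_a$ with $a\neq1$ is semisimple. By Lemma \ref{lemma: weight}, some power $b$ of $a$ is represented by an element acting trivially on $M_0$. On $M_j$, this element is killed by the separable polynomial $\prod_{i\leq j}(x-b^i)$. So a power of $\sigma_a$ is semisimple, and hence so is $\sigma_a$. This proves the claim.

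\emph{Step 3: the moment condition.}
Trivialise the Tate twist, so that $N[1/p]\subset Q$. Let $\lambda\colon Q\to R$ be $R$-linear, scaled so that $\lambda(C_{2d})\subset\Lambda$. It induces compatible maps $N\to\Lambda$ and $M_j\to R/\fm_\chi^{j+1}$. For $e\in N^{G'}$, put $f(a)=\lambda(\sigma_ae)$. By Step 2, $f\bmod\fm_\chi^{j+1}$ is a polynomial of degree at most $j$ on each coset of $\Gamma_n$.

Let $\Lambda'=\Z_p[[p^{-c}T]]$. A character of $p^{-c}T$ of order $p^n$ restricts to a character of $T$ of order $p^{\max(n-c,0)}$. Therefore $f\colon1+p^{k+c}\Z_p\to\Lambda'$ satisfies the moment condition, and $f(0)\in\Lambda'$ by Proposition \ref{prop: interp}.

\emph{Step 4: conclusion.}
The group $G'$ acts $\Lambda$-linearly on $N$. Since $\mathrm{End}_\Lambda(N)$ is Noetherian, finitely many of the operators $g-1$ span all the others over $\Lambda$. Flatness of $\widehat R$ then gives $\widehat N^{G'}=N^{G'}\otimes_\Lambda\widehat R$.

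Write a $G$-invariant $\eta\in\widehat N$ as a finite sum $\sum\theta_ie_i$, with $\theta_i\in\widehat R$ and $e_i\in N^{G'}$. With $f_i(a)=\lambda(\sigma_ae_i)$, we have
\[ \lambda(\eta)=\lambda(\sigma_a\eta)=\sum_i\sigma_a(\theta_i)f_i(a). \]
For $a$ near $1$, each coefficient on the right is a polynomial in $a$. At $a=0$, the series $\sigma_a(\theta_i)$ becomes the constant term of $\theta_i$. Hence $\lambda(\eta)\in R'=\Lambda'[1/p]$.

This holds for every $\lambda$, so reflexivity gives $\eta\in Q\otimes_RR'$. The boundary of $\eta$ vanishes in $C_{2d-1}\otimes\widehat R$, and therefore in $C_{2d-1}\otimes R'$. Thus $\eta\in N\otimes_\Lambda R'$.
\end{proof}

\section{Algebraicity of bounded classes}\label{sec: tate}

In this section $K$ is a finite extension of $\Q_p$.

\subsection{Divisible differential forms}

Let $L$ be a rank one valued field extension of $\C_p$, not necessarily complete. The module $\Omega_{\cO_L/\cO_{\C_p}}$ is torsion free \cite[Theorem 6.5.20]{GR03}. We denote it by $\Omega_L^+$, and regard it as a submodule of $\Omega_{L/\C_p}$.

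\begin{definition}
Let $(U_m)$ be a tower of finite \'etale covers of a smooth $K$-variety $U$. A $1$-form $\omega$ on $U_{\C_p}$ is \emph{divisible} if $x^*\omega\in\bigcap_mp^m\Omega_L^+$, for every such $L$ and every $x\in U(L)$ which lifts to $\varprojlim U_m(L)$.
\end{definition}

For example, if $u$ is a unit on $U$, then $d\log u$ is divisible in the tower of its $p$-power roots. Indeed, $d\log y\in p^{-1}\Omega^+_L$ for all $y\in L^\times$, as one sees by scaling $y$ so that $|p|\leq|y|\leq1$.

\begin{setup}\label{setup}
Let $S$ be proper and geometrically connected over $K$. Let $\beta=\sum c_ih_i$ be a formal linear combination of morphisms $h_i\colon S\to B$, with $c_i\in p^{-t}\Z_p$. Put $T=p^{-t}T_pB$, and let $(S_m)$ be a $T$-tower with geometric monodromy
\[ \sum c_ih_{i*}\colon\pi_1(S_{\Kb})\to T. \]
For an integral subvariety $W\subset S_{\Kb}$, let $c(W)$ be the dimension of the kernel of $d\beta=\sum c_i\,dh_i\colon T_xW\to\Lie B$ at a general point $x$.
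\end{setup}

If $\beta$ is a single morphism, then $c(W)$ is the dimension of a general fibre of $\beta|_W$.

\begin{lemma}\label{lemma: div}
In Setup \ref{setup}, let $\omega$ be an invariant $1$-form on $B$. Then $\beta^*\omega=\sum c_ih_i^*\omega$ is divisible on every smooth locally closed subvariety of $S$.
\end{lemma}

\begin{proof}
After scaling we may take $t=0$. Embed $B$ in a projective space. Every $z\in B(L)$ has integral coordinates in one of the standard affine charts, and in each chart $\omega$ is the restriction of a polynomial form. So there is a constant $e$, independent of $z$, with $z^*\omega\in p^{-e}\Omega^+_L$.

Choose integers $n_i\equiv c_i\bmod p^m$. Over $\Kb$, the cover $S_m$ is the pullback of $[p^m]$ along $\sum n_ih_i$. If $x$ lifts to $S_m(L)$, then $\sum n_ih_i(x)=p^mz$ for some $z\in B(L)$. Therefore
\[ x^*\beta^*\omega=p^mz^*\omega+\sum(c_i-n_i)\,h_i(x)^*\omega\in p^{m-e}\Omega_L^+.\qedhere \]
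\end{proof}

\subsection{The top cohomology group of a tower}

\begin{proposition}\label{prop: top}
Let $U$ be smooth of dimension $e$, with a tower in which the divisible forms generate $\Omega^1_{U_{\C_p}}$. Then:
\begin{enumerate}
\item $\rH^i_c(U_\infty,\Z/p^n)=0$ for $i>e$ and all $n$;
\item for $r\neq0$, every map $\lambda\colon\rH^e_c(U_\infty,\QZ)\to\QZ(r)$ which is equivariant for an open subgroup of $G$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a compactification $\overline U$ of $U$. Let $\overline U_m$ be its normalisation in $U_m$, and $j$ the inclusion of $U_m$. Let $\mathcal U_m$ be the adic space of $\overline U_{m,\C_p}$. The primitive comparison theorem for constructible sheaves on proper varieties \cite[Theorem 3.13]{Sch13} says that
\[ \rH^i_c(U_m,\Z/p^n)\otimes\cO_{\C_p}\to\rH^i(\mathcal U_{m,\text{\'et}},j_!\cO^+/p^n) \]
is an almost isomorphism.

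Take a compatible system of points $x_m\in\mathcal U_m$ lying over $U$. Let $L$ be the union of the residue fields of the underlying points of the schemes $U_{m,\C_p}$, with the associated rank one valuation. The space $\Omega_{L/\C_p}$ is spanned by pullbacks of divisible forms, so $\Omega^+_L=\Omega_{L/\C_p}$. It follows that $\Omega_L^+\otimes\cO_{\overline L}\to\Omega^+_{\overline L}$ is surjective, that is, $\Omega_{\cO_{\overline L}/\cO_L}=0$. Thus $L$ is deeply ramified, and its completion is perfectoid \cite[Proposition 6.6.6]{GR03}.

On the adic spectrum of a perfectoid field, the \'etale cohomology of $\cO^+/p^n$ is almost equal to its analytic cohomology \cite[Proposition 7.13]{Sch12}. These groups compute the stalks, on $\varprojlim|\mathcal U_m|$, of the direct images from the \'etale sites \cite[\S2.4]{Hub96}. At boundary points the stalks are zero. Hence
\[ \varinjlim_m\rH^i(|\mathcal U_m|,j_!\cO^+/p^n)\to\varinjlim_m\rH^i(\mathcal U_{m,\text{\'et}},j_!\cO^+/p^n) \]
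is also an almost isomorphism. The space $|\mathcal U_m|$ is spectral of Krull dimension $e$, so has cohomological dimension at most $e$ \cite{Sch92}. This proves (1).

For (2), pass to the colimit over $n$, which replaces $\cO^+/p^n$ by $\cO/\cO^+$. Through the two almost isomorphisms, a $p$-power multiple of $\lambda$ gives equivariant $\cO_{\C_p}$-linear maps
\[ \lambda_m\colon\rH^e(|\mathcal U_m|,j_!\cO/\cO^+)\to(\C_p/\cO_{\C_p})(r). \]
Let $\cO_0$ be the sheaf-theoretic inverse image on $|\mathcal U_m|$ of the structure sheaf of the adic space of $\overline U_m$ over $K$. By density, $\cO_0\otimes_K\C_p\to\cO/\cO^+$ is surjective on stalks. As $\rH^e$ is right exact, the source of $\lambda_m$ is a quotient of $M\otimes_K\C_p$, where $M=\rH^e(|\mathcal U_m|,j_!\cO_0)$.

Now $|\mathcal U_m|$ is the inverse limit of the corresponding spectral spaces over finite extensions of $K$. Every $y\in M$ is therefore fixed by an open subgroup of $G$. The map $a\mapsto\lambda_m(y\otimes a)$ is then an element of
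\[ \Hom_{\cO_{\C_p}}(\C_p,\C_p/\cO_{\C_p})(r)=\C_p(r) \]
fixed by an open subgroup. It vanishes by Tate's theorem \cite{Tat67}. So all the $\lambda_m$ are zero, and $\lambda$ is killed by a power of $p$. By (1) the source of $\lambda$ is divisible, whence $\lambda=0$.
\end{proof}

\begin{corollary}\label{cor: corank}
In Setup \ref{setup}, let $W\subset S_{\Kb}$ be integral, with $e=\dim W$ and $c=c(W)$. For every small enough dense open $U\subset W$:
\begin{enumerate}
\item $\rH^i_c(U_\infty,\QZ)=0$ for $i>e+c$;
\item if $c\neq d$, every map $\rH_c^{e+c}(U_\infty,\QZ)\to\QZ(-d)$ which is equivariant for an open subgroup of $G$ is zero.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $U$ smooth, with units $u_1,\dots,u_c$ such that the $d\log u_i$ and the forms $\beta^*\omega$ generate $\Omega^1_U$. Enlarge $K$ so that these data are defined over it. Let $U'_m$ be obtained from $U_m$ by extracting $p^m$-th roots of the $u_i$. By Lemma \ref{lemma: div}, Proposition \ref{prop: top} applies to $(U'_m)$. The Hochschild--Serre spectral sequence
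\[ \rH^a\bigl(\Z_p(1)^c,\rH^b_c(U'_\infty,\QZ)\bigr)\Rightarrow\rH_c^{a+b}(U_\infty,\QZ) \]
is concentrated in the range $a\leq c$, $b\leq e$. This gives (1). The top cohomology of $\Z_p(1)^c$ is the module of coinvariants twisted by $-c$. So $\rH_c^{e+c}(U_\infty,\QZ)$ is an equivariant quotient of $\rH^e_c(U'_\infty,\QZ)(-c)$, which gives (2).
\end{proof}

\subsection{The support of an invariant class}

\begin{theorem}\label{theo: tate}
In Setup \ref{setup}, assume that $\dim W+c(W)\leq2d$ for every integral closed $W\subset S_{\Kb}$. Let $\eta\in N$ be fixed by an open subgroup of $G$. Then its image $\eta_0\in\rH_{2d}(S,\Z_p)(-d)$ is a $\Z_p$-linear combination of classes of $d$-dimensional integral subvarieties $D\subset S_{\Kb}$, such that the tower splits over a dense open subset of each $D$.
\end{theorem}

\begin{proof}
All cohomology in this proof has coefficients in $\QZ$. By Corollary \ref{cor: corank}(1), excision and Noetherian induction, $\rH^i_c(U_\infty)=0$ for $i>2d$ and every locally closed $U\subset S_{\Kb}$. So if $Z$ is closed and $U$ is open in $Z$, the sequence
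\[ \rH_c^{2d}(U_\infty)\to\rH^{2d}(Z_\infty)\to\rH^{2d}((Z\setminus U)_\infty)\to0 \]
is exact. In particular, $\rH^{2d}(S_\infty)$ surjects onto $\rH^{2d}(Z_\infty)$.

View $\eta$ as a functional on $\rH^{2d}(S_\infty)$, and choose a minimal closed $Z$ such that $\eta$ factors through $\rH^{2d}(Z_\infty)$. By surjectivity, the induced functional is equivariant for an open subgroup of $G$. Let $D$ be an irreducible component of $Z$, and $U\subset D$ a small dense open subset which is open in $Z$. By minimality, the functional is non-zero on $\rH_c^{2d}(U_\infty)$. Corollary \ref{cor: corank} forces first $\dim D+c(D)=2d$, and then $c(D)=d$. Hence $\dim D=d$.

The group $\rH^{2d}_c(U_m)$ is now a sum of copies of $\QZ(-d)$, one for each geometric component. The transition maps multiply by the degrees of the covering maps between components. The colimit is non-zero, so the geometric monodromy over $U$ is a finite subgroup of $T$, and is therefore trivial.

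Finally, $\eta_0$ factors through $\rH^{2d}(Z)=\bigoplus_D\QZ(-d)$. This says that it is a $\Z_p$-linear combination of the classes $[D]$.
\end{proof}

\section{Reconstruction from the rational homotopy type}\label{sec: main}

Let $K$ again be finitely generated over $\Q$. Let $X$ and $Y$ satisfy $(*)$, and let $\alpha\colon\cA(Y)\to\cA(X)$ be a Galois-invariant equivalence. The two varieties have the same dimension $d$. In \S\ref{sec: graph} and \S\ref{sec: alg} we replace $K$ by a finite extension over which both have rational points, and use these to embed $X$ and $Y$ in their Albanese varieties $A$ and $B$.

\subsection{The graph of an equivalence}\label{sec: graph}

Let $\phi\colon V_pA\to V=V_pB$ be dual to $\rH^1(\alpha)$. By Faltings' theorem \cite{Fal84}, $\phi$ is an invertible element of $\Hom(A,B)\otimes\Q_p$. Put
\[ S=X\times Y,\qquad\beta=\phi\circ\mathrm{pr}_X-\mathrm{pr}_Y. \]
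This is a $\Q_p$-linear combination of morphisms $S\to B$. For $T$ large enough, the same combination of pullbacks of the torsors $[p^m]\colon B\to B$ defines a $T$-tower on $S$. Let $\xi\in\rH^1(S,V)$ be its geometric class.

\begin{lemma}\label{lemma: height}
This tower satisfies the hypothesis of Theorem \ref{theo: bounded}.
\end{lemma}

\begin{proof}
Suppose that $\rH_{2d+i}(S,\kappa(\mathfrak p))\neq0$, with $i\geq1$. By the K\"unneth formula, one of $X$ and $Y$ has non-zero twisted homology in some degree $d+a$ with $a\geq\lceil i/2\rceil$. Both $\phi(T_pA)$ and $T_pB$ have finite index in $T$. So $R$ is flat over the rational group algebras of $\rH_1(A(\C),\Z)$ and of $\rH_1(B(\C),\Z)$. By Lemma \ref{lemma: jump} and going down, $\mathfrak p$ has height at least $4\lceil i/2\rceil\geq i+2$.
\end{proof}

Let $\eta_0\in\rH_{2d}(S,\Q_p)(-d)$ be the functional $u\otimes w\mapsto\tr_X(u\cup\alpha(w))$.

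\begin{proposition}\label{prop: graph}
After enlarging $T$ and twisting the tower, $\eta_0$ lifts to a $G$-invariant element of $\widehat N$.
\end{proposition}

\begin{proof}
Let $\gamma=(\mathrm{id},\alpha)\colon\cA(S)\to\cA(X)$. It commutes with $G$ in the homotopy category, and $\gamma(\xi)=0$ by the definition of $\phi$.

The sheaf $\cP_1$ is an extension of the constant sheaf $V^\vee$ by $\Q_p$, with class $\xi$ up to sign. So $\gamma^*\cP_1$ splits, and the retractions $\gamma^*\cP_1\to\Q_p$ form a torsor under $V$. Since $\cP_j=\Sym^j\cP_1$, each retraction extends uniquely to an algebra map $\gamma^*\cP\to\Q_p$. Choose one, and let $\eta\in\widehat N$ be the composite
\[ \rH^{2d}(S,\cP)\to\rH^{2d}(X,\gamma^*\cP)\to\rH^{2d}(X,\Q_p)=\Q_p(-d). \]
It lifts $\eta_0$, so it is non-zero.

Changing the retraction composes $\eta$ with a translation of $\cP$, that is, multiplies it by $[v]$ for some $v\in V$. By \S\ref{sec: rht}, the set $\{[v]\eta\}$ depends only on the homotopy class of $\gamma$. It is therefore stable under $G$, and
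\[ g\eta=[b_g]\eta\qquad\text{for some }b_g\in V. \]

By Lemma \ref{lemma: height} and Theorem \ref{theo: bounded}(1), $\widehat N$ is torsion free. So $b_g$ is unique, and $b$ is a cocycle. To see that it is continuous, choose $\lambda\colon Q\to R$ with $\lambda(\eta)\neq0$, say of $\fm$-adic order $j$. Then
\[ \lambda(g\eta)-\lambda(\eta)\equiv b_g\,\lambda(\eta)\pmod{\fm^{j+2}}. \]
This determines $b_g$ linearly from the image of $g\eta$ in the continuous representation $\rH_{2d}(S,R/\fm^{j+2})(-d)$. We now enlarge $T$ to contain the image of $b$, and twist by $-b$.
\end{proof}

\subsection{Algebraicity of the graph}\label{sec: alg}

By Proposition \ref{prop: graph} and Theorem \ref{theo: bounded}, after enlarging $T$ again, a non-zero multiple of $\eta_0$ lifts to a $G$-invariant element of $N$. Embed $K$ in a finite extension of $\Q_p$, and $\Kb$ in $\overline\Q_p$. After this base change we are in Setup \ref{setup}.

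\begin{lemma}\label{lemma: semismall}
Every integral closed $W\subset S_{\overline\Q_p}$ satisfies $\dim W+c(W)\leq2d$.
\end{lemma}

\begin{proof}
This is clear if $c(W)=0$. Otherwise, over a dense open subset of $W$, the kernels of $d\beta$ define a projective bundle of total dimension $\dim W+c(W)-1$. A point of this bundle is a pair $(x,y)$ together with a line spanned by a vector $(u,d\phi(u))$, where $u\in T_xX$ and $d\phi(u)\in T_yY$. Send this point to $(x,[u])\in\PP(TX)$.

The map $d\phi$ is invertible, and a non-zero vector is tangent to $Y$ at only finitely many points by \S\ref{sec: ample}. So our map has finite fibres. As $\dim\PP(TX)=2d-1$, the inequality follows.
\end{proof}

\begin{proposition}\label{prop: graphs}
The element $\phi$ is an isomorphism of abelian varieties. On cohomology, $\alpha$ is a $\Q_p$-linear combination of maps $f^*$, where each $f\colon X_{\Kb}\to Y_{\Kb}$ is an isomorphism of the form $x\mapsto\phi(x)+b$.
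\end{proposition}

\begin{proof}
We work over $\overline\Q_p$. By Lemma \ref{lemma: semismall} and Theorem \ref{theo: tate}, we have $\eta_0=\sum m_D[D]$ with $m_D\in\Q_p$, where the tower splits over a dense open subset of each $D$. It then splits over a resolution $\widetilde D$. Writing $\pi_A$ and $\pi_B$ for the induced maps from $\Alb(\widetilde D)$ to $A$ and $B$, this means that
\[ \phi\circ V_p\pi_A=V_p\pi_B. \]

Since $\eta_0$ is non-zero on $\rH^{2d}(X)\otimes1$, some $D$ dominates $X$. For this $D$ the map $\pi_A$ is surjective, so it has a section up to isogeny. It follows that $\phi\in\Hom(A,B)\otimes\Q$. Let $E\subset A\times B$ be the abelian subvariety which is the graph of this quasi-isogeny. The displayed equality shows that every $D$ lies in a coset $E_D$ of $E$.

The projection $E_D\to A$ is a connected finite \'etale cover. Its pullback to $X$ is connected, because $\pi_1(X)\to\pi_1(A)$ is surjective. This pullback is smooth of dimension $d$ and contains $D$, so it equals $D$. The same holds for $Y$, and therefore
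\[ D=E_D\times_AX=E_D\times_BY. \]

Suppose that $(0,b)\in E$. By the first description, each $D$ is stable under translation by $(0,b)$. By the second, $D$ maps onto $Y$, so $Y$ is stable under the translation $t_b$. The class $\eta_0$ is then invariant under $\mathrm{id}\times t_b$, which by Poincar\'e duality says that $\alpha\circ t_b^*=\alpha$. Thus $t_b$ acts trivially on $\rH^*(Y)$. Its Lefschetz number is the Euler characteristic of $Y$, which is non-zero. So $t_b$ has a fixed point, and $b=0$. In the same way, $(a,0)\in E$ implies $a=0$.

Hence $E$ is the graph of an isomorphism, and each $D$ is the graph of an isomorphism $f\colon X\to Y$ of the stated form. There are finitely many such $f$ by \S\ref{sec: ample}, so they are defined over $\Kb$. The equality $\eta_0=\sum m_D[D]$ now reads $\alpha=\sum m_Df^*$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{theo: main}
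Let $X$ and $Y$ be varieties satisfying $(*)$ over a finitely generated field $K$ of characteristic zero, and let $\alpha\colon\cA(Y)\to\cA(X)$ be a Galois-invariant equivalence.
\begin{enumerate}
\item There is an isomorphism $f\colon X_{\Kb}\to Y_{\Kb}$ with $f^*=\alpha$ on $\rH^1(Y,\Q_p)$.
\item Suppose that no non-zero translation of the Albanese variety preserves $Y_{\Kb}$. Then $f$ is unique, is defined over $K$, and satisfies $f^*=\alpha$ on $\rH^*(Y,\Q_p)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Any of the maps $f$ in Proposition \ref{prop: graphs} proves (1).

Two isomorphisms with the same effect on $\rH^1$ differ by a translation preserving $Y_{\Kb}$, so $f$ is unique in case (2). Since $\alpha$ is Galois-invariant, the conjugates of $f$ over the original field $K$ also induce $\alpha$ on $\rH^1$. They equal $f$, so $f$ descends to $K$. By uniqueness and Proposition \ref{prop: graphs}, $\alpha$ is a scalar multiple of $f^*$ on cohomology. Looking at $\rH^0$, we see that the scalar is $1$.
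\end{proof}

In case (2), uniqueness shows that $\alpha\mapsto f$ is compatible with composition. It is thus a functorial retraction of the natural map from $K$-isomorphisms to Galois-invariant equivalences, as in \cite[Theorem 1.2]{SS16}.

The algebra $\cA(X)$ is formal for every smooth projective $X$ \cite[\S5]{Del80}. For the varieties considered here, formality can never be made compatible with the Galois action.

\begin{corollary}
If $X$ satisfies $(*)$, there is no Galois-invariant equivalence between $\cA(X)$ and the algebra $\rH^*(X,\Q_p)$ with zero differential.
\end{corollary}

\begin{proof}
Otherwise, multiplication by $2^i$ on $\rH^i$ would give a Galois-invariant self-equivalence of $\cA(X)$. By Theorem \ref{theo: main}(1), multiplication by $2$ would then be an automorphism of the non-zero abelian variety $\Alb(X)$, which is impossible.
\end{proof}

\end{document}
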